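\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\B}{\mathbb B}
\newcommand{\Q}{\mathcal Q}
\newcommand{\M}{\mathcal M}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}

\title[A Riemann mapping theorem]{A Riemann mapping theorem for smooth
domains of finite type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By a theorem of Chern and Ji, a simply connected bounded domain with
spherical boundary is biholomorphic to the ball. We consider boundaries
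which are spherical only at their strictly pseudoconvex points. For
real-analytic boundaries, the local maps into the sphere are known to
continue through the remaining points by the reflection principle.

We prove this continuation property for $C^\infty$ hypersurfaces, in all
dimensions. First, we show that the developing map of a generically flat
hypersurface extends smoothly across the Levi degeneracy set, under a
finite-order condition which holds at every pseudoconvex point of finite
type. Second, we deduce that a simply connected, smoothly bounded
pseudoconvex domain of finite type can be mapped properly onto the ball if
and only if its strictly pseudoconvex boundary points are spherical.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}
Which domains in $\C^N$, $N\ge2$, can be mapped onto the unit ball $\B$,
and can this be decided from local data on the boundary? For strictly
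pseudoconvex domains the answer is classical. Pinchuk \cite{Pi} showed that
a local equivalence between a strictly pseudoconvex real-analytic
hypersurface and the sphere continues along all paths. Burns and Shnider
\cite{BS} studied the resulting developing map. Chern and Ji \cite{CJ}
proved that a simply connected bounded domain with spherical boundary is
biholomorphic to $\B$, and Nemirovski and Shafikov \cite{NS} treated
arbitrary fundamental groups.

For a weakly pseudoconvex domain one has to allow branching, as the map
$(z,w)\mapsto(z^m,w)$ of the domain $\{|z|^{2m}+|w|^2<1\}$ shows. The
problem of deciding when a proper map to $\B$ exists was studied for
real-analytic boundaries in $\C^2$ by Barletta and Bedford \cite{BB}; see
also \cite{KLS}. An obvious necessary condition is that the strictly
pseudoconvex boundary points be spherical. To prove sufficiency, one must
carry the developing map through the Levi-degenerate points.

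On \emph{real-analytic} hypersurfaces this can be done by the theorems of
Shafikov \cite{Sh}, Shafikov and Verma \cite{SV}, and Mir and Zaitsev
\cite{MZ}. These are the results closest to ours. The last of them is a key
step in the proof of the Cheng--Yau conjecture for real-analytic domains by
Hsiao, Huang and Li \cite{HHL}. For smooth boundaries, the developing map
has recently been analysed at the edge of a spherical cap \cite{Hext}, in
order to exclude weakly pseudoconvex points when the Bergman metric is
Einstein.

To our knowledge, the continuation problem itself has remained open for
$C^\infty$ hypersurfaces, even in $\C^2$. The proofs just mentioned move the
map along Segre varieties, and a smooth hypersurface has none. Moreover, its
Levi degeneracy set is a priori just the zero set of a smooth function. It
might cut the hypersurface into infinitely many pieces, each with its own
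developing map.

In this paper we solve the problem for smooth pseudoconvex hypersurfaces of
finite type, in every dimension. In fact, we work with the following larger
class. Throughout, smooth means $C^\infty$.

\begin{definition}\label{adm}
A smooth real hypersurface $M\subset\C^N$ is \emph{admissible} at $p$ if it
is essentially finite at $p$ (see Section~\ref{segre}) and its Levi
determinant does not vanish to infinite order at $p$.
\end{definition}

Finite D'Angelo type implies essential finiteness. At a pseudoconvex point
of finite type, the Levi determinant vanishes to finite order \cite{Ni}.
Thus \emph{a pseudoconvex hypersurface of finite type is admissible
everywhere}. So are all hypersurfaces of finite type in $\C^2$, and all
compact real-analytic hypersurfaces in $\C^N$.

\subsection{Extension of the developing map}
We call $M$ \emph{flat} at a point if a neighborhood of this point admits a
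smooth CR-diffeomorphism onto an open piece of a nondegenerate hyperquadric
$\Q\subset\mathbb{CP}^N$. Such a map is a \emph{developing map}. When $\Q$
is the sphere, we say \emph{spherical}. Two developing maps on a connected
set differ by a projective transformation \cite{CM}. Hence a developing map
continues along every path consisting of flat points.

\begin{theorem}\label{ext}
Let $M\subset\C^N$, $N\ge2$, be a connected smooth real hypersurface,
admissible at each point. Suppose that $M$ is flat, with model $\Q$, on a
connected component $S$ of its Levi-nondegenerate set. Then:

\smallskip
\noindent{\rm(i)} $S$ is the whole Levi-nondegenerate set, and
$M\setminus S$ has zero $(2N-2)$-dimensional Hausdorff measure.

\smallskip
\noindent{\rm(ii)} Every point of $M$ has a connected neighborhood $U$ with
a smooth CR-map $H\colon U\to\Q$ which is a local diffeomorphism precisely
on $S\cap U$. Such a map is unique up to a projective automorphism of $\Q$.

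\smallskip
\noindent In particular, every developing map continues along every path in
$M$ as a smooth CR-map into $\Q$.
\end{theorem}

\begin{remark}
The theorem cannot be reduced to the real-analytic case. Let
$\varphi(w)=\varepsilon\exp(-(1-w)^{-1/2})$ with $\varepsilon>0$ small, and
consider the domain $\{|z^2+\varphi(w)|^2+|w|^2<1\}$. Its boundary is smooth
and of finite type, and $H=(z^2+\varphi(w),w)$ sends it to the sphere. The
degeneracy set is the curve $\{z=0\}$. Along this curve the first component
of $H$ vanishes to infinite order at $(0,1)$, but not identically. In a
real-analytic realization, both the curve and $H$ would be analytic. Hence
near $(0,1)$ the boundary is not CR-diffeomorphic to any real-analytic
hypersurface.
\end{remark}

\begin{remark}
Some finiteness assumption is needed in Theorem~\ref{ext}. The hypersurface
$\im w=\re w\,\tan|z|^2$ is spherical off $\{w=0\}$ near the origin, and
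$(z,\log w)$ is a developing map to the Heisenberg model. As a map to the
sphere, it approaches its limit at $w=0$ at the rate $1/|\log|w||$, so it has
no smooth extension. See \cite{KS13} for the theory of such examples.
\end{remark}

\subsection{Mappings onto the ball}
Theorem~\ref{ext} has the following global consequence, in which
pseudoconvexity is part of the conclusion.

\begin{theorem}\label{dev}
Let $D\subset\C^N$, $N\ge2$, be a bounded domain whose boundary is smooth,
connected and admissible at each point. Suppose that the strictly
pseudoconvex points of $\partial D$ are spherical. Then $D$ is pseudoconvex,
and any developing map of $\partial D$ extends to a holomorphic map from the
universal covering of $D$ to $\B$. Each of its branches is smooth up to
$\partial D$ and sends $\partial D$ to $\partial\B$.
\end{theorem}

We can now state the extension of the Chern--Ji theorem.

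\begin{theorem}\label{rmt}
Let $D\subset\C^N$, $N\ge2$, be a simply connected, smoothly bounded
pseudoconvex domain of finite type. The following are equivalent.

\smallskip
\noindent{\rm(a)} $\partial D$ is spherical at its strictly pseudoconvex
points.

\smallskip
\noindent{\rm(b)} There is a proper holomorphic map $H\colon D\to\B$.

\smallskip
\noindent The map $H$ is unique up to an automorphism of $\B$. It is
biholomorphic if and only if $D$ is strictly pseudoconvex.
\end{theorem}

Near a strictly pseudoconvex boundary point of a bounded pseudoconvex domain
$D=\{\rho<0\}\subset\C^2$, the Bergman kernel has the form
$\phi\rho^{-3}+\psi\log(-\rho)$ with $\phi,\psi$ smooth (see
\cite{En,HHL}). If $\psi=O(\rho^2)$ there, then the boundary is spherical
there, by a theorem of Burns and Graham \cite{Gr}. Theorem~\ref{rmt}
therefore gives a weakly pseudoconvex form of Ramadanov's conjecture.

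\begin{corollary}
Let $D\subset\C^2$ be a simply connected, smoothly bounded pseudoconvex
domain of finite type. If $\psi=O(\rho^2)$ near every strictly pseudoconvex
boundary point, then $D$ is a finite branched covering of the ball.
\end{corollary}

\begin{remark}
Our results do not cover domains with non-admissible boundary points. We do
not know whether the finite type assumption can be dropped from
Theorem~\ref{rmt}.
\end{remark}

\subsection{Principal method}
The Segre varieties of a Levi-nondegenerate hypersurface solve a second
order differential system; this goes back to Segre and Cartan (see
\cite{Su}). Kossovskiy, Lamel and Shafikov \cite{KS16,KL} showed that at
degenerate points one can still work with this system, regarded as a
singular one. In \cite{KL}, comparing coefficients in the jet variable gives
linear equations with meromorphic coefficients, whose solutions are then
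continued along paths. We use this technique on the level of Taylor series.

In Section~3 we show that the system of a generically flat hypersurface has
formal meromorphic coefficients at a degenerate point $p$. We integrate it
at the generic point of the formal Segre variety of $p$. Projective duality,
used in the convergent setting in \cite{KS13}, then brings the solution back
to $p$. The resulting formal map turns out to be a limit of genuine
developing maps based at nearby points.

In Section~4 we show that all maps with jets close to this formal one
satisfy a complete system which is \emph{regular} at $p$. Here we use a
reflection identity of Lamel's type \cite{La} and the Segre chain argument
of Baouendi, Ebenfelt and Rothschild \cite{BER99}, in the smooth form due to
Kim and Zaitsev \cite{KZ}; compare \cite{EL}. Finally, we integrate the
complete system along the segments issuing from one flat point, and prove
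that almost none of them meets the degeneracy set.

\section{Preliminaries}

\subsection{Formal Segre varieties of a smooth hypersurface}\label{segre}
We refer to \cite{BER} for the background. Let $N=n+1$ and $p=0$. Choose
coordinates $Z=(z,w)\in\C^n\times\C$ with $T^c_0M=\{w=0\}$, and let $\rho$
be a defining function. The indices $a,b,c$ run from $1$ to $n$, and
$i,j,k,l$ from $1$ to $N$.

Near $0$, the forms $dZ_i,d\bar z_a$ are a complex coframe on $M$. Let
$X_i,\bar L_a$ be the dual frame. These vector fields commute, and
CR-functions are those annihilated by all $\bar L_a$. Put
\[
s_a=-\rho_{z_a}/\rho_w,\qquad s_{ab}=(X_a+s_aX_N)s_b,\qquad
\lambda=\det(\bar L_bs_a).
\]
The function $\lambda$ is the Levi determinant, up to a nonvanishing factor.

For $x\in M$ near $0$, the Taylor series of $\rho$ at $x$ defines a formal
hypersurface $\M_x$ in the variables $(Z,\zeta)$. Here $Z$ denotes the
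displacement from $x$, and $\zeta=(\chi,\tau)$ replaces $\bar Z$. We can
write $\M_x$ in either of the forms
\[
w=\Theta_x(z,\zeta),\qquad \tau=\bar\Theta_x(\chi,Z).
\]
The coefficients of $\Theta_x$ are smooth functions of $x$, and a bar on a
series conjugates its coefficients. For fixed $\zeta$, the first equation
describes the Segre variety $Q_\zeta$. Both $(Z,\chi)$ and $(z,\zeta)$ are
coordinates on $\M_x$.

The Taylor series at $x$ of a smooth function on $M$ is a formal function on
$\M_x$. In the coordinates $(Z,\chi)$, the fields $X_i$ and $\bar L_a$ act as
$\partial/\partial Z_i$ and $\partial/\partial\chi_a$. In particular, the
Taylor series of a CR-function lies in $\C[[Z]]$. The Taylor series of $s_a$
and $s_{ab}$ are $\partial_{z_a}\Theta_x$ and
$\partial_{z_a}\partial_{z_b}\Theta_x$.

At $x=0$ we drop the subscript, and denote Taylor series by a hat. Since
$\hat s_a=\Theta_{z_a}=-\bar\Theta_{z_a}/\bar\Theta_w$, we have, up to units,
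\begin{equation}\label{levi}
\hat\lambda=\det\frac{\partial(\Theta,\Theta_z)}{\partial\zeta}
=\det\bigl(\bar\Theta_Z,\ \partial_{\chi_1}\bar\Theta_Z,\ \dots,\
\partial_{\chi_n}\bar\Theta_Z\bigr).
\end{equation}

The Segre variety $Q_0$ is parametrized by $\sigma(t)=(t,\Theta(t,0))$, where
$t=(t_1,\dots,t_n)$. The hypersurface is \emph{essentially finite} at $0$ if
the coefficients of the powers of $\chi$ in
$\bar\Theta(\chi,Z)-\bar\Theta(\chi,0)$ generate an ideal of finite
codimension in $\C[[Z]]$. In that case $M$ is of finite commutator type at
$0$, hence at all nearby points. We set $\K=\Frac\C[[t]]$.

\begin{lemma}\label{ess}
Let $M$ be essentially finite at $0$.

\smallskip
\noindent{\rm(a)} The vectors
$(\partial_\chi^\alpha\bar\Theta_Z)(0,\sigma(t))$, $\alpha\in\mathbb N^n$,
span $\K^N$.

\smallskip
\noindent{\rm(b)} The series $\bar\Theta(\chi,\sigma(t))$ depends on $t$, and
the substitution $\zeta=(\chi,\bar\Theta(\chi,\sigma(t)))$ is injective on
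$\C[[\zeta]]$.
\end{lemma}

\begin{proof}
The restrictions of the above generators to $Q_0$ generate an ideal of
finite codimension in $\C[[t]]$, so they have generic rank $n$. The vector
with $\alpha=0$ is a nonzero conormal to $Q_0$. This gives (a) and the first
part of (b). Consequently the substitution in (b) has generic rank $N$, and
so it is injective.
\end{proof}

\subsection{The Schwarzian tensor and the associated equations}\label{schw}
We recall some standard facts \cite{Yo}. They are algebraic, and hold over
any field of characteristic zero. They apply both to formal maps and to
smooth maps on $M$; in the latter case $\partial_i$ means $X_i$.

Let $H$ be a map into $\C^N\subset\mathbb{CP}^N$ with nonzero Jacobian
$J=\det(\partial_iH)$. Put $\gamma_i=-\partial_iJ/((N+1)J)$. The
\emph{Schwarzian tensor} $\Sigma=\Sigma(H)$ is defined by
\begin{equation}\label{S1}
\partial_i\partial_jH+\gamma_i\partial_jH+\gamma_j\partial_iH
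=\sum_k\Sigma^k_{ij}\partial_kH .
\end{equation}
It is symmetric in $i,j$ and trace-free. It does not change when $H$ is
followed by a projective transformation. By such a transformation, the values
of $H$, of the invertible matrix $(\partial_iH)$, and of $\gamma$ at one
point can be prescribed arbitrarily.

The components of $J^{-1/(N+1)}(1,H)$ solve the linear system
\begin{equation}\label{S2}
\partial_i\partial_j\phi=\sum_k\Sigma^k_{ij}\partial_k\phi+P_{ij}\phi,\qquad
P_{ij}=\frac1{N-1}\Bigl(\sum_{k,l}\Sigma^l_{ik}\Sigma^k_{lj}
-\sum_k\partial_k\Sigma^k_{ij}\Bigr).
\end{equation}
In particular,
$\partial_i\gamma_j=\sum_k\Sigma^k_{ij}\gamma_k+P_{ij}-\gamma_i\gamma_j$.
Together with \eqref{S1}, this shows that
\begin{equation}\label{S3}
\begin{gathered}
\text{each }\partial^\beta H,\ |\beta|\ge2,\text{ is a universal polynomial}\\
\text{in }\partial_iH,\ \gamma_i\text{ and the derivatives of }\Sigma.
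\end{gathered}
\end{equation}
The compatibility conditions of \eqref{S2} are differential polynomial
equations $\mathcal W(\Sigma)=0$, satisfied by every Schwarzian tensor.
Conversely, a symmetric trace-free tensor of formal power series with
$\mathcal W(\Sigma)=0$ is the Schwarzian tensor of an invertible formal map.

For $s=(s_1,\dots,s_n)$ put $e_a=\partial_a+s_a\partial_N$ and
\[
\Phi_{ab}(\Sigma;s)=\sum_cs_c\Sigma^c(e_a,e_b)-\Sigma^N(e_a,e_b).
\]
This expression is linear in $\Sigma$ and polynomial in $s$. A graph
$w=w(z)$ is sent by $H$ into a hyperplane exactly when the second derivatives
of $H(z,w(z))$ lie in the span of the first ones. By \eqref{S1}, this
amounts to
\begin{equation}\label{geod}
w_{z_az_b}=\Phi_{ab}(\Sigma(H);w_z).
\end{equation}

\begin{lemma}\label{unique}
Let $\mathbb F$ be a field of characteristic zero, and let
$s(u)\in\mathbb F[[u_1,\dots,u_n]]^n$ have nonzero Jacobian determinant. If
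$\Sigma$ is a symmetric trace-free tensor over $\mathbb F$ and
$\Phi(\Sigma;s(u))=0$, then $\Sigma=0$.
\end{lemma}

\begin{proof}
The series $s_a(u)$ are algebraically independent, so $\Phi(\Sigma;s)=0$
identically in $s$. This means that $\Sigma(e,e)$ lies in every hyperplane
containing $e$. Thus $\Sigma(e,e)$ is proportional to $e$ for all $e$. Such a
tensor is pure trace.
\end{proof}

\subsection{Zeros of formally holomorphic functions}
The second half of the next proof is Derridj's argument on characteristic
points \cite{De}.

\begin{lemma}\label{null}
Let $M$ be of finite commutator type. Let $J$ be a smooth function on $M$
vanishing on a closed set $E$. Suppose that at each point of $E$ the Taylor
series of $J$ is a nonzero element of $\C[[Z]]$. Then $E$ has zero
$2n$-dimensional Hausdorff measure.
\end{lemma}

\begin{proof}
At each point of $E$, some derivative $y$ of $\re J$ or $\im J$ satisfies
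$y=0$ and $dy\ne0$. So $E$ is covered by countably many smooth hypersurfaces
$Y=\{y=0,\ dy\neq0\}$ of $M$. Suppose that $E\cap Y$ has positive measure in
$Y$. Recall that a smooth function on $Y$ which vanishes on a measurable set
vanishes to infinite order at the density points of that set.

Let $x$ be a density point of $E\cap Y$. The Taylor series of $J$ at $x$ is a
nonzero formal holomorphic series vanishing on $Y$. Hence $Y$ is not generic
at $x$, that is, $T_xY=T^c_xM$. It follows that $Vy=0$ almost everywhere on
$E\cap Y$, for every field $V$ of a local frame of $T^cM$. At a density
point, therefore, all these fields are formally tangent to $Y$. So are their
commutators, which contradicts the type condition.
\end{proof}

\section{The formal developing map}

In Sections~3, 4.1 and 4.2 we make the following assumptions. \emph{The
hypersurface $M$ is admissible at $p=0$. It is flat on a connected component
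$S$ of its Levi-nondegenerate set. In some real chart, $\overline S$ contains
a truncated open cone with vertex $0$.} The cone is used in two ways.

\smallskip
\noindent(C1) A smooth function vanishing on $S$ has zero Taylor series at
$0$.

\smallskip
\noindent(C2) If $g$ is smooth and $\hat g\neq0$, there are $m$ and points
$q_j\in S\setminus\{0\}$ with $q_j\to0$ and $|g(q_j)|\ge|q_j|^m$.

\smallskip
\noindent For (C2), take points on a ray of the cone along which the leading
part of $g$ is nonzero, and move them slightly into $S$.

\subsection{The associated singular system}
The Schwarzian tensors of the developing maps agree on overlaps. They define
a tensor $\Sigma$ on $S$, near $0$, whose components are CR-functions. The
Taylor series of a developing map at $x\in S$ sends the Segre varieties of
$\M_x$ into hyperplanes. By \eqref{geod},
\begin{equation}\label{E}
s_{ab}=\Phi_{ab}(\Sigma;s)\quad\text{on }S.
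\end{equation}

\begin{proposition}\label{sing}
There is a symmetric trace-free tensor $\widehat\Sigma$ over $\Frac\C[[Z]]$
such that $\mathcal W(\widehat\Sigma)=0$ and
\begin{equation}\label{Ehat}
\Theta_{z_az_b}=\Phi_{ab}(\widehat\Sigma;\Theta_z)\quad\text{on }\M.
\end{equation}
Moreover, there are a smooth tensor $\nu$ and a smooth function $\delta$ on
$M$ near $0$ such that $\Sigma=\nu/\delta$ on $S\cap\{\delta\ne0\}$ and, in
the coordinates $(Z,\chi)$,
\[
\widehat\Sigma=\frac{\hat\nu(Z,\chi)}{\hat\delta(Z,\chi)}
=\frac{\hat\nu(Z,0)}{\hat\delta(Z,0)},\qquad \hat\delta(\sigma(t),0)\neq0 .
\]
\end{proposition}

\begin{proof}
\textbf{Step 1.} Let $d$ be the dimension of the space of symmetric
trace-free tensors. Applying all operators $\bar L^\alpha$ to \eqref{E}, we
get an infinite linear system $\mathsf A\Sigma=\mathsf b$ in $d$ unknowns.
Its coefficients are smooth on $M$ near $0$, and it is solvable on $S$. By
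(C1), all minors of size $d+1$ of
$(\hat{\mathsf A}\,|\,\hat{\mathsf b})$ vanish.

Setting $\chi=0$, we obtain a system over $\Frac\C[[Z]]$. It is the expansion
of \eqref{Ehat} in powers of $\chi$. Since $\hat\lambda\ne0$,
Lemma~\ref{unique} shows that $\hat{\mathsf A}(Z,0)$ has rank $d$. The system
therefore has a unique solution $\widehat\Sigma$, and \eqref{Ehat} holds.
Differentiating \eqref{Ehat} in $\chi$, we see that
$\hat{\mathsf A}\widehat\Sigma=\hat{\mathsf b}$ also before setting $\chi=0$.

\smallskip
\textbf{Step 2.} We claim that $\hat\lambda(\sigma(t),\chi)\ne0$. The
conjugate of \eqref{Ehat} is
\begin{equation}\label{Ebar}
\bar\Theta_{\chi_a\chi_b}
=\Phi_{ab}\bigl(\Sigma^*(\chi,\bar\Theta);\bar\Theta_\chi\bigr),
\end{equation}
where $\Sigma^*(\zeta)$ is the conjugate of $\widehat\Sigma$. Differentiate
\eqref{Ebar} in $Z$ and put $Z=\sigma(t)$. By Lemma~\ref{ess}(b), the
denominator of $\Sigma^*$ stays nonzero under this substitution. Hence the
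vector $y=\bar\Theta_Z(\chi,\sigma(t))$ satisfies equations
\[
y_{\chi_a\chi_b}=c_{ab}\,y+\sum_c c^c_{ab}\,y_{\chi_c}
\]
with scalar coefficients in $\Frac\C[[t,\chi]]$. So all $\chi$-derivatives of
$y$ lie in the span of $y,y_{\chi_1},\dots,y_{\chi_n}$. By
Lemma~\ref{ess}(a), this span has dimension $N$. The claim now follows from
\eqref{levi}.

\smallskip
\textbf{Step 3.} By Step 2 and Lemma~\ref{unique},
$\hat{\mathsf A}(\sigma(t),0)$ has rank $d$ over $\K$. Choose $d$ rows of
$\mathsf A$ whose determinant $\delta$ satisfies
$\hat\delta(\sigma(t),0)\ne0$. Cramer's rule gives $\nu$ and the stated
formulas. Finally, for large $m$ the expression
$\delta^m\mathcal W(\nu/\delta)$ is smooth and vanishes on $S$. By (C1),
$\mathcal W(\widehat\Sigma)=0$.
\end{proof}

\subsection{Solving the system at the degenerate point}
The tensor $\widehat\Sigma$ has a pole at $0$ in general. Nevertheless, it
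comes from a map without poles.

\begin{proposition}\label{formal}
There is a formal map $\widehat H\in\C[[Z]]^N$ with $\widehat H(0)=0$,
nonzero Jacobian $\hat J$, and $\Sigma(\widehat H)=\widehat\Sigma$.
\end{proposition}

\begin{proof}
\textbf{Step 1.} We expand all series at the point $(\sigma(t),0)$ of $\M$,
with coefficients in $\K$. Write $Z=\sigma(t)+Y$ and $z=t+u$. At this point,
both $(Y,\chi)$ and $(u,\zeta)$ are formal coordinates on $\M$, and
\[
Y=Y(u,\zeta)=\bigl(u,\ \Theta(t+u,\zeta)-\Theta(t,0)\bigr).
\]
The expansion is an injective homomorphism
$\C[[z,\zeta]]\to\K[[u,\zeta]]$, which is the inclusion on $\C[[\zeta]]$.

By Proposition~\ref{sing}, the tensor $\widehat\Sigma(\sigma(t)+Y)$ has
entries in $\K[[Y]]$ and satisfies $\mathcal W=0$. So it equals $\Sigma(h)$
for an invertible formal map $h\in\K[[Y]]^N$.

\smallskip
\textbf{Step 2.} Put $F(u,\zeta)=(1,h(Y(u,\zeta)))$. By \eqref{Ehat} and
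\eqref{geod}, the second $u$-derivatives of $F$ lie in the span of the first
ones. Thus the hyperplane spanned by $F,F_{u_1},\dots,F_{u_n}$ does not
depend on $u$. The covector
\[
g(\zeta)=\bigl(F\wedge F_{u_1}\wedge\dots\wedge F_{u_n}\bigr)\big|_{u=0}
\in\K[[\zeta]]^{N+1}
\]
therefore satisfies $g(0)\ne0$ and
\begin{equation}\label{dual}
g(\zeta)\cdot(1,h(Y))=0\quad\text{on }\M .
\end{equation}
In an affine chart centered at $[g(0)]$, the map $[g]$ is a formal map
$G\in\K[[\zeta]]^N$ with $G(0)=0$.

Solving \eqref{dual} for $w$, we see that $\Theta(t,\zeta)$ and
$\Theta_z(t,\zeta)$ are formal functions of $G(\zeta)$. Since
$\hat\lambda\neq0$, formula \eqref{levi} shows that $G$ has nonzero Jacobian.

\smallskip
\textbf{Step 3.} For fixed $Y$, identity \eqref{dual} says that $G$ sends the
graph $\tau=\bar\Theta(\chi,\sigma(t)+Y)$ into a hyperplane. By \eqref{geod},
equation \eqref{Ebar} holds with $\Sigma(G)$ in place of $\Sigma^*$. Hence
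\[
\Phi\bigl(\Sigma(G)-\Sigma^*;\bar\Theta_\chi\bigr)=0 .
\]
In the coordinates $(u,\zeta)$, both tensors are independent of $u$. The
Jacobian of $\bar\Theta_\chi$ with respect to $u$ is the conjugate of
$\hat\lambda$, so it is nonzero. Lemma~\ref{unique}, over the field
$\Frac\K[[\zeta]]$, gives $\Sigma(G)=\Sigma^*$.

\smallskip
\textbf{Step 4.} It remains to pass from $\K$ to $\C$. Let $R\subset\K$ be
the $\C$-algebra generated by the coefficients of $G$ and by the inverse of
one nonzero coefficient of its Jacobian. It has at most countable dimension,
and $\C$ is uncountable. So the residue field of a maximal ideal of $R$ is
$\C$, and there is a $\C$-algebra homomorphism $R\to\C$. Apply it to the
coefficients of $G$.

The Jacobian remains nonzero. After clearing denominators, the equation
$\Sigma(G)=\Sigma^*$ is a family of polynomial relations over $\C$ among the
coefficients of $G$, so it is preserved. The conjugate of the resulting map
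is $\widehat H$.
\end{proof}

\subsection{Approximation by developing maps}
For a Hermitian matrix $A$ of size $N+1$, let $\Q_A$ be the hyperquadric
$\{f^{T}A\bar f=0\}$. We write $\hat f=(1,\widehat H)$, and denote the
conjugate series by $\hat f^*(\zeta)$.

\begin{proposition}\label{approx}
There are a nondegenerate Hermitian matrix $A$, points $q_j\in S$ tending to
$0$, and developing maps $H_j$ into $\Q_A$, defined near $q_j$, such that
\begin{equation}\label{conv}
X^\beta H_j(q_j)\to\partial^\beta\widehat H(0)\quad\text{for all }\beta .
\end{equation}
Moreover,
\begin{equation}\label{quad}
\hat f(Z)^TA\hat f^*(\zeta)=0\quad\text{on }\M,
\end{equation}
and the Taylor coefficients of $\hat f^*(\bar\sigma(\chi))$ span a space of
dimension $N$.
\end{proposition}

\begin{proof}
By Borel's theorem, there is a smooth map $H^\circ\colon M\to\C^N$ whose
Taylor series at $0$ is $\widehat H$. Let $J^\circ=\det(X_iH^\circ)$. By
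(C2), we can choose $q_j\in S$ tending to $0$ with
$|\delta J^\circ|(q_j)\ge|q_j|^m$.

The expression $\delta J^\circ(\Sigma(H^\circ)-\nu/\delta)$ is smooth, and
its Taylor series at $0$ is zero. Hence every derivative of
$\Sigma(H^\circ)-\Sigma$ at $q_j$ is $O(|q_j|^r)$ for all $r$. On the other
hand, the quantities $\gamma_i$ of $H^\circ$ and the derivatives of
$\Sigma(H^\circ)$ at $q_j$ are bounded by negative powers of $|q_j|$.

Let $H_j$ be the projective image of a developing map at $q_j$ for which the
values of $H$, $X_iH$ and $\gamma_i$ at $q_j$ are the same as for $H^\circ$.
By \eqref{S3}, $X^\beta(H_j-H^\circ)(q_j)\to0$. This gives \eqref{conv}.

Each $H_j$ takes values in a hyperquadric $\Q_{A_j}$ with $\|A_j\|=1$.
Passing to a subsequence, we have $A_j\to A\ne0$. Write the equation of
$\Q_{A_j}$ for the Taylor series of $H_j$ on $\M_{q_j}$, and pass to the
limit in each coefficient. This gives \eqref{quad}.

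We prove the nondegeneracy of $A$ and the last assertion by one argument.
Let $\zeta(r)$ be either the identity map, with $N$ variables $r$, or
$\bar\sigma(r)$, with $n$ variables. Put $v(r)=A\hat f^*(\zeta(r))$. Suppose
that $v\ne0$, and that $v$ and its first derivatives are linearly dependent
over $\Frac\C[[r]]$. Then there is a nonzero vector field $\xi$ in $r$, with
coefficients in this field, such that $\xi v$ is a multiple of $v$.

Substitute $Z=(z,\Theta(z,\zeta(r)))$ and $\zeta=\zeta(r)$ in \eqref{quad},
and apply $\xi$. We get
\[
(\hat f_w^{\,T}v)\cdot\xi\bigl[\Theta(z,\zeta(r))\bigr]=0 .
\]
If the first factor vanished, differentiating \eqref{quad} in $z$ would show
that $v$ annihilates $\hat f$ and all its first derivatives. But these $N+1$
vectors are independent, because $\hat J$ stays nonzero under our
substitution. (For $\zeta=\bar\sigma$, this is the conjugate of
Lemma~\ref{ess}(b).) Therefore
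\begin{equation}\label{xi}
\xi\bigl[\Theta(z,\zeta(r))\bigr]=0 .
\end{equation}

Take first $\zeta(r)=r$. Here $v\neq0$, since the components of $\hat f^*$
are linearly independent. If $A$ were singular, then $v$ and its first
derivatives would be dependent. Equation \eqref{xi} would then contradict
\eqref{levi}. Thus $A$ is nondegenerate.

Take next $\zeta=\bar\sigma$. Now $v(0)\ne0$. If the Taylor coefficients of
$\hat f^*\circ\bar\sigma$ spanned a space of dimension less than $N$, then
\eqref{xi} would hold again. This contradicts the conjugate of
Lemma~\ref{ess}(a). The dimension is also at most $N$, by \eqref{quad} with
$Z=0$.

Finally, since $A$ is nondegenerate, there are projective transformations
tending to the identity which carry $\Q_{A_j}$ to $\Q_A$. Composing $H_j$
with them does not affect \eqref{conv}.
\end{proof}

\section{Continuation across the degeneracy set}

\subsection{A regular complete system}
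By a \emph{formal solution at $x\in M$} we mean a map $h\in\C[[Z]]^N$,
possibly with a constant term, such that $f=(1,h)$ satisfies
$f(Z)^TA\bar f(\zeta)=0$ on $\M_x$. Examples are $\widehat H$ at $x=0$, and
the Taylor series of smooth CR-maps into $\Q_A\cap\C^N$. We write $j^kh$ for
the collection of derivatives of $h$ of order at most $k$.

\begin{proposition}\label{complete}
For all sufficiently large $k$, there are a neighborhood $\mathcal O$ of
$(0,j^k\widehat H(0))$ and a smooth map $\Psi$ on $\mathcal O$ such that
\[
j^{k+1}h(0)=\Psi\bigl(x,j^kh(0)\bigr)
\]
for every formal solution $h$ at $x$ with $(x,j^kh(0))\in\mathcal O$.
\end{proposition}

\begin{proof}
By Proposition~\ref{approx}, there are multi-indices
$\alpha_1,\dots,\alpha_N$ such that the vectors
$\partial_\chi^{\alpha_i}(\hat f^*\circ\bar\sigma)(0)$ are independent. Let
$\kappa=\max|\alpha_i|$. Every formal solution satisfies
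\[
f(Z)^TA\,\partial_\chi^{\alpha_i}
\bigl[\bar f(\chi,\bar\Theta_x(\chi,Z))\bigr]=0,\qquad i=1,\dots,N .
\]
We view these as $N$ linear equations for $h(Z)$. For $x=0$, $h=\widehat H$
and $Z=\chi=0$, the equations on $f$ have rank $N$, and their solutions are
the multiples of $\hat f(0)=(1,0)$. So the determinant of the system for $h$
is nonzero there.

Solve for $h(Z)$, and differentiate in $Z$ with $\chi$ fixed. For every $r$
we obtain
\begin{equation}\label{refl}
j^rh(Z)=R_r\bigl(j^{\kappa+r}\bar\Theta_x(\chi,Z),\,
j^{\kappa+r}\bar h(\zeta)\bigr)\quad\text{on }\M_x .
\end{equation}
Here $R_r$ is rational, and its denominator is a power of the above
determinant. The conjugate identity holds as well.

By Lemma~\ref{ess}(b), there is an index $a$ such that
$\partial_{\chi_a}[\Theta(t,\bar\sigma(\chi))]\ne0$. Let $\eta$ be a scalar
variable, and let $\chi'$ be $\chi$ with $\chi_a$ replaced by $\chi_a+\eta$.
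Consider the Segre chain
\begin{align*}
\zeta^1&=(\chi,\bar\Theta_x(\chi,0)), & Z^2&=(t,\Theta_x(t,\zeta^1)),\\
\zeta^3&=(\chi',\bar\Theta_x(\chi',Z^2)), & Z^4&=(z,\Theta_x(z,\zeta^3)).
\end{align*}
Using \eqref{refl} and its conjugate alternately, we express in turn
$j^{3\kappa}\bar h(\zeta^1)$, $j^{2\kappa}h(Z^2)$, $j^\kappa\bar h(\zeta^3)$
and $h(Z^4)$ through $\Lambda=j^{4\kappa}h(0)$. The constant terms of the
four denominators are nonzero at $(x,\Lambda)=(0,j^{4\kappa}\widehat H(0))$,
hence in a neighborhood of this point. Thus
\begin{equation}\label{chain}
h(Z^4)=T_{x,\Lambda}(z,\eta,t,\chi),
\end{equation}
where all coefficients of the series $T_{x,\Lambda}$ are smooth functions of
$(x,\Lambda)$ in that neighborhood.

At $z=\eta=0$ we have $\zeta^3=\zeta^1$ and $Z^4=0$, identically in
$(t,\chi)$. Let $\Delta_x(t,\chi)$ be the Jacobian of $(z,\eta)\mapsto Z^4$
at $z=\eta=0$. Differentiating the identities $\Theta_x(0,\zeta^1)=0$ and
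$\bar\Theta_x(\chi,Z^2)=\bar\Theta_x(\chi,0)$ in $\chi_a$, we find
\[
\Delta_x=-\,\partial_\tau\Theta_x(0,\zeta^1)\cdot
\partial_w\bar\Theta_x(\chi,Z^2)\cdot
\partial_{\chi_a}\bigl[\Theta_x(t,\zeta^1)\bigr].
\]
The first two factors are units. So $\Delta_0\ne0$, by the choice of $a$.

Apply the chain rule to \eqref{chain} at $z=\eta=0$. For $|\beta|=r\ge1$ it
gives an identity in $\C[[t,\chi]]$ of the form
\[
\Delta_x^{2r-1}\,\partial^\beta h(0)=T^\beta_{x,\Lambda}(t,\chi),
\]
where the right-hand side is a polynomial in the $(z,\eta)$-derivatives of
$Z^4$ and $T_{x,\Lambda}$ at $z=\eta=0$. Choose a monomial whose coefficient
in $\Delta_0^{2r-1}$ is nonzero. Its coefficient in $\Delta_x^{2r-1}$ is
nonzero for $x$ near $0$. Comparing the coefficients of this monomial, we
express $\partial^\beta h(0)$ as a smooth function of $(x,\Lambda)$. It
remains to take $k\ge4\kappa$ and $r=k+1$.
\end{proof}

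\subsection{Extension along segments}

\begin{proposition}\label{local}
There are a neighborhood $U$ of $0$ in $M$ and a smooth CR-map
$H\colon U\to\Q_A$ such that $H$ is a local diffeomorphism precisely on
$S\cap U$. The set $U\setminus S$ has zero $2n$-dimensional Hausdorff
measure.
\end{proposition}

\begin{proof}
Take $k$ in Proposition~\ref{complete} larger than the vanishing order of
$\hat J$. After shrinking $\mathcal O$, every formal map whose $k$-jet occurs
in $\mathcal O$ has a nonzero Jacobian series.

If $H$ is a smooth CR-map into $\Q_A$, then its jet
$y=(X^\beta H)_{|\beta|\le k}$ consists of CR-functions, so that
$dy=\sum_i(X_iy)\,dZ_i$. By Proposition~\ref{complete}, as long as
$(x,y(x))\in\mathcal O$, it satisfies a system
\begin{equation}\label{pfaff}
dy=\omega(x,y).
\end{equation}
Here $\omega$ is a vector-valued $1$-form on $M$, depending smoothly on
$(x,y)\in\mathcal O$. We do not claim that \eqref{pfaff} is integrable.

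\smallskip
\textbf{Step 1.} Identify a neighborhood $U$ of $0$ in $M$ with a small ball
in $\mathbb R^{2n+1}$, on which $M$ is of finite commutator type. Restricted
to a segment in $U$, system \eqref{pfaff} is an ordinary differential
equation. If $U$ is small enough, its solutions with initial values near
$j^k\widehat H(0)$ exist on the whole segment and stay in $\mathcal O$.

By \eqref{conv}, we can take $q=q_j\in U$ so that the $k$-jet of $H_j$ at $q$
is such an initial value. For $x\in U$, let $y(x)$ be the value at $x$ of the
corresponding solution along $[q,x]$. Then $y$ is smooth on $U$. Let $H$ be
its component of order zero, and let $J=\det(X_iH)$.

\smallskip
\textbf{Step 2.} The set
\[
\Omega=\{x\in U:\ [q,x]\subset S\}
\]
is open and star-shaped. So $H_j$ continues to a local CR-diffeomorphism
$\Omega\to\Q_A\subset\mathbb{CP}^N$. Along a segment $[q,x]\subset\Omega$,
consider the points at which this continuation is finite and has $k$-jet
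$y$. They form a closed set by continuity, and an open set by
\eqref{pfaff} and uniqueness for ordinary differential equations. Hence the
continuation equals $H$ on $\Omega$, and its $k$-jet equals $y$.

Thus the smooth functions $\bar L_aH$, $(1,H)^TA(1,\bar H)$ and
$y_\beta-X^\beta H$ vanish on $\Omega$. They therefore vanish to infinite
order on $\overline\Omega\cap U$. At each $x\in\overline\Omega\cap U$, the
Taylor series of $H$ is a formal solution with $k$-jet $y(x)$. In
particular, the Taylor series of $J$ at $x$ is a nonzero element of
$\C[[Z]]$. By Lemma~\ref{null}, the set
\[
E=\{x\in\overline\Omega\cap U:\ J(x)=0\}
\]
has zero $2n$-dimensional measure.

\smallskip
\textbf{Step 3.} Suppose that $x\in\overline\Omega\cap U$ and $J(x)\ne0$.
Then $M$ is formally equivalent to $\Q_A$ at $x$, so $\lambda(x)\ne0$. Since
$S$ is closed in the Levi-nondegenerate set, $x\in S$.

Now let $x\in U\setminus\Omega$. The first point of $[q,x]$ outside $S$ lies
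in $\overline\Omega$, and hence, by the above, in $E$. So
$U\setminus\Omega$ is covered by the rays from $q$ through the points of
$E$. Their union has Lebesgue measure zero. Therefore $\Omega$ is dense in
$U$. It follows that $H$ is a smooth CR-map from $U$ to $\Q_A$, that
$E=\{J=0\}$, and that $U\setminus E\subset S$.

\smallskip
\textbf{Step 4.} It remains to see that $J\ne0$ on $S\cap U$. Take a small
ball $U'\subset S\cap U$ with a developing map $H'$. A closed set of zero
$2n$-dimensional measure does not disconnect $U'$. So $H$ and $H'$ differ by
a single projective transformation on $U'\setminus E$. By continuity, the
same holds on $U'$.
\end{proof}

\subsection{Proof of the extension result}

\begin{proof}[Proof of Theorem~\ref{ext}]
Let $M_0$ be the interior of $\overline S$ in $M$. It is nonempty. If
$M_0\neq M$, then, since $M$ is connected, there is a coordinate ball in
$M_0$ whose boundary contains a point $p\notin M_0$. The assumptions of
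Section~3 hold at $p$. By Proposition~\ref{local}, $S$ is dense near $p$, so
$p\in M_0$. This contradiction shows that $\overline S=M$.

Hence $S$ is the whole Levi-nondegenerate set, and Proposition~\ref{local}
applies at every point of $M$. The hyperquadric $\Q_A$ is projectively
equivalent to $\Q$. This proves (i) and the existence part of (ii).

By (i), $S\cap U$ is connected and dense in $U$ for every connected open set
$U\subset M$. Two maps as in (ii) thus differ by one projective automorphism
of $\Q$. This gives uniqueness, and with it continuation along paths.
\end{proof}

\section{Domains with generically spherical boundary}

\subsection{Extension to the interior}
We follow the approach of \cite{NS}. It rests on Kerner's theorem \cite{Ke}:
\emph{for a domain $V$ in a Stein manifold, the envelope of holomorphy of the
universal covering of $V$ is the universal covering of the envelope of
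holomorphy of $V$.}

\begin{proof}[Proof of Theorem~\ref{dev}]
A boundary point farthest from the origin is strictly pseudoconvex. So are
all points of its component $S$ in the Levi-nondegenerate set. By
Theorem~\ref{ext}, $S$ is dense in $\partial D$. Hence $D$ is pseudoconvex.
Moreover, $\partial D$ is covered by open sets carrying smooth CR-maps into
$\partial\B$, which locally differ by automorphisms of $\B$.

Each boundary point is of finite commutator type. So the CR-functions given
near this point all extend holomorphically to one and the same side,
smoothly up to the boundary \cite{Tr,BER}. This is the side of $D$, because
there is a holomorphic function on $D$, smooth on $\overline D$, which does
not extend past any boundary point \cite{Ca80}. By the maximum principle,
the extensions of our nonconstant maps take values in $\B$.

By compactness, there is a thin collar $V\subset D$ of $\partial D$ in which
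these extensions continue along all paths. They define a holomorphic map
$H\colon\widetilde V\to\B$ on the universal covering. By Hartogs' theorem,
the envelope of holomorphy of $V$ is $D$. By Kerner's theorem, $H$ extends
to the universal covering $\widetilde D$ of $D$. So do the functions
$(1-\langle H,v\rangle)^{-1}$ for $|v|\le1$, and hence
$H(\widetilde D)\subset\B$.

Finally, $\pi_1(V)\to\pi_1(D)$ is onto, since $D$ is Stein and $N\ge2$ (see
\cite[Section~2.3]{NS}). So every branch of $H$ near $\partial D$ is one of
the local extensions constructed above.
\end{proof}

\subsection{Proof of the Riemann mapping theorem}

\begin{proof}[Proof of Theorem~\ref{rmt}]
The boundary of $D$ is connected and admissible. If (a) holds, then
Theorem~\ref{dev} gives a holomorphic map $H\colon D\to\B$, smooth on
$\overline D$, with $H(\partial D)\subset\partial\B$. Such a map is proper.

Conversely, let $H\colon D\to\B$ be proper. Pseudoconvex domains of finite
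type satisfy Condition~R \cite{Ca87}, so $H$ is smooth on $\overline D$
\cite{BC,DF}. By the Hopf lemma, $|H|^2-1$ is a defining function of $D$.
Its Levi form is the pull-back of that of the sphere. Hence the Jacobian of
$H$ is nonzero at a boundary point exactly when this point is strictly
pseudoconvex. At these points $H$ is a developing map, which proves (a). Any
two proper maps differ by an automorphism of $\B$ near such a point, and so
everywhere.

If $D$ is strictly pseudoconvex, the Jacobian has no zeros on $\partial D$,
and hence none in $D$. Then $H$ is an unbranched covering of $\B$, so it is
biholomorphic. If $H$ is biholomorphic, then $H^{-1}$ is also smooth up to
the boundary \cite{BC,DF}, and $D$ is strictly pseudoconvex.
\end{proof}

\end{document}
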